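# The exact norm of Virasoro annulus operators and the canonical cocycle on its maximal domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Neretin computed the canonical cocycle of highest weight representations on the semigroup of smooth annuli. We attach a normalized, possibly unbounded, operator to every pair of non-overlapping univalent functions, and compute its norm exactly in every unitary highest weight module. The bounded operators form a semigroup that does not depend on the highest weight, and we compute the canonical cocycle on all of it. Its group of units is the Weil–Petersson group, which we identify with the closure of $\mathrm{Diff}(S^1)$ in the projective unitary group. In particular, all unitary highest weight representations extend to $H^s$ diffeomorphisms for $s>3/2$, and $3/2$ cannot be lowered.

## 1. Introduction

### 1.1. Previous results

Let $\bar\Gamma=\Gamma\cup\mathrm{Diff}(S^1)$ be the Neretin–Segal semigroup, where $\Gamma$ consists of annuli with smooth, disjoint, parametrized boundaries. It acts projectively in highest weight modules [N1]. Normalize the operators by $\langle N(A)v,v\rangle=1$, where $v$ is the highest weight vector. The main theorem of [N2] states that
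$$N(A)N(B)=e^{h\lambda+c\mu}N(AB),$$
with explicit contour integrals $\lambda,\mu$. To my knowledge, the strongest extensions of these representations are the following.

* Henriques and Tener [HT] construct bounded operators for annuli whose **smooth** boundaries may touch. They bound the norms from above using the Fewster–Hollands inequality [FH].
* Carpi, Del Vecchio, Iovieno and Tanimoto [CDIT] extend positive energy representations to $H^s$ diffeomorphisms for **$s>3$**. For certain Fock space representations, [DIT] reaches $s>2$. Whether this holds for general $c$ is stated as open in [CDIT].
* For free bosons, Weil–Petersson homeomorphisms are unitarily implementable, by Shale's criterion and their Hilbert–Schmidt characterization (see [TT], [Sh, §4]). That argument needs a Fock realization.

We remove all regularity assumptions, treat all unitary weights, and replace upper bounds by an equality.

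### 1.2. Definitions

**Pairs.** Let $\mathbb D$ be the unit disc and $\mathbb D^*$ its exterior in $\hat{\mathbb C}$. A *pair* $A=(f,g)$ consists of univalent maps $f:\mathbb D\to\hat{\mathbb C}$ and $g:\mathbb D^*\to\hat{\mathbb C}$ with $f(0)=0$, $g(\infty)=\infty$, and disjoint images $\Omega_+$ and $\Omega_-$. Pairs are taken up to a common nonzero factor. Convergence of pairs means locally uniform convergence after normalizing $g'(\infty)=1$. Put
$$q(A)=\frac{f'(0)}{g'(\infty)},\qquad A_r=(f_r,g_r)=\big(f(rz),\,g(z/r)\big),\qquad A^\dagger=(g^\sharp,f^\sharp),$$
where $0<r\le1$ and $g^\sharp(z)=1/\overline{g(1/\bar z)}$. It is classical that $|q|\le1$.

A *welding pair* is one for which $\Omega_\pm$ are the two sides of a quasicircle. We identify it with the quasisymmetric homeomorphism $g^{-1}\circ f$ of $S^1$.

A pair is *smooth* if $f,g$ extend to smooth embeddings of the closed discs, and either these have disjoint images or $A$ is a welding pair. The smooth pairs form $\bar\Gamma$. A smooth pair is *analytic* if $f,g$ extend conformally across $S^1$. For any pair $A$ and $r<1$, the pair $A_r$ is analytic and lies in $\Gamma$.

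**Operators.** Let $V=L(h,c)$ be a nontrivial irreducible unitary highest weight module, so $h\ge0$ and $c>0$. Our conventions are
$$[L_m,L_n]=(m-n)L_{m+n}+\tfrac c{12}(m^3-m)\delta_{m+n,0},\qquad L_n^*=L_{-n},$$
with $\|v\|=1$ and $L_nv=0$ for $n>0$. Let $H$ be the completion of $V$, and let $\Lambda=L_0-h$ be the degree operator.

The group of formal series $a_1z+a_2z^2+\cdots$, $a_1\ne0$, has a standard representation $R$ on $V$. It is determined by $R(qz)=q^\Lambda$ and $\partial_\epsilon R(z+\epsilon z^{n+1})|_{\epsilon=0}=L_n$ for $n\ge1$. For any pair define a sesquilinear form by
$$\langle N(A)\xi,\eta\rangle=\langle R(f)\xi,R(g^\sharp)\eta\rangle,\qquad \xi,\eta\in V. \tag{1}$$
We call these numbers the *entries* of $N(A)$, and identify bounded forms with operators on $H$. Then
$$\langle N(A)v,v\rangle=1,\qquad N(A^\dagger)=N(A)^*,\qquad N(A_r)=r^\Lambda N(A)r^\Lambda. \tag{2}$$
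On $\bar\Gamma$ these are Neretin's normalized operators, written in our conventions (Lemma 2).

**Energy.** Write $\mathcal D(\Phi)=\frac1\pi\int|\nabla\Phi|^2$ for real $\Phi$, and $\|u\|^2=\mathcal D(\operatorname{Im}u)$ for holomorphic $u$. Let
$$u_f=\log(zf'/f),\qquad u_g=\log(zg'/g),$$
with $u_f(0)=u_g(\infty)=0$. The *winding function* $\varphi_A$ equals $\operatorname{Im}u_f\circ f^{-1}$ on $\Omega_+$ and $\operatorname{Im}u_g\circ g^{-1}$ on $\Omega_-$. With $\inf\emptyset=\infty$, define
$$D(A)=\inf\{\mathcal D(\Phi):\ \Phi\in W^{1,2}(\hat{\mathbb C}),\ \Phi=\varphi_A\text{ on }\Omega_+\cup\Omega_-\}.$$

For $A\in\Gamma$, the region between $\Omega_\pm$ is conformal to $\{e^{-\tau}<|z|<1\}$ for a unique $\tau=\tau(A)$. In general let $\tau(A)$ be the decreasing limit of $\tau(A_r)$ as $r\uparrow1$. By continuity of the modulus this is consistent on $\Gamma$, and $\tau=0$ when the closures of $\Omega_\pm$ meet. Put
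$$a(A)=-\log|q(A)|-\tau(A),\qquad E(A)=D(A)-2a(A),\qquad \mathcal W=\{A:D(A)<\infty\}.$$

**The Weil–Petersson group.** The group $\mathrm{WP}$ consists of the welding pairs with finite Loewner energy [TT, W]
$$I^L=\|\log f'\|^2+\|\log g'\|^2+4\log|q|.$$
Their curves are the *Weil–Petersson curves*. We use the usual topology on $\mathrm{WP}$: convergence of pairs together with convergence of $\log f'$ and $\log g'$ in the seminorm $\|\cdot\|$.

**Sewing.** Let $A=(f_A,g_A)$ and $B=(f_B,g_B)$, and suppose that $f=f_A$ and $g=g_B$ map onto quasidiscs. There are conformal maps $F$ on the interior of $g(S^1)$ and $G$ on the exterior of $f(S^1)$, onto the two sides of a quasicircle, such that
$$F(0)=0,\qquad G(\infty)=\infty,\qquad F\circ g=G\circ f=:\psi\quad\text{on }S^1.$$
They are unique up to a common factor. Define $AB=(F\circ f_B,\,G\circ g_A)$. For welding pairs this is composition of homeomorphisms.

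### 1.3. Results

**Theorem 1 (exact norm).** *For every pair $A$,*
$$\boxed{\ \|N(A)\|=\exp\Big(h\,a(A)+\frac c{48}E(A)\Big).\ }$$
*In particular, $N(A)$ is bounded if and only if $A\in\mathcal W$.*

**Theorem 2 (the cocycle on its maximal domain).**

(a) *If $A\in\mathcal W$, then $\Omega_\pm$ are bounded by Weil–Petersson curves. Under sewing, $\mathcal W$ is a semigroup with group of units $\mathrm{WP}$.*

(b) *For all $A,B\in\mathcal W$, with $f=f_A$ and $g=g_B$,*
$$N(A)N(B)=e^{h\lambda+c\mu}N(AB), \tag{3}$$
$$\lambda=\frac1{2\pi i}\int_{S^1}\log\frac\psi z\;d\log\frac gf,\qquad \mu=\frac1{48\pi i}\int_{S^1}\log\psi'\;d\log\frac{f'}{g'}. \tag{4}$$
*The second integral is the pairing of $H^{1/2}$ with $H^{-1/2}$. Moreover $e^\lambda=q(AB)/(q(A)q(B))$.*

(c) *A bounded operator of rank greater than one is a weak limit of a sequence $s_nN(A_n)$, with $s_n\in\mathbb C$ and $A_n\in\bar\Gamma$, if and only if it is a multiple of $N(A)$ for some $A\in\mathcal W$.*

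(d) *For arbitrary $(h,c)\in\mathbb C^2$, formula (3) holds entrywise in the Verma module, with the product understood as the Abel sum $\lim_{r\uparrow1}N(A)r^\Lambda N(B)$.*

**Theorem 3 (the closure of the diffeomorphism group).**

(a) *For $\gamma\in\mathrm{WP}$, the operator $\hat U(\gamma)=N(\gamma)/\|N(\gamma)\|$ is unitary, and*
$$\langle\hat U(\gamma)v,v\rangle=|q(\gamma)|^h\,e^{-cI^L(\gamma)/48}.$$
*The map $\hat U$ extends the projective representation of $\mathrm{Diff}(S^1)$. It is an isomorphism of topological groups from $\mathrm{WP}$ onto the strong closure of the image of $\mathrm{Diff}(S^1)$ in $PU(H)$.*

(b) *The representation extends continuously to the group $\mathrm{Diff}^s$ of $H^s$ diffeomorphisms for every $s>3/2$. For $s<3/2$ it has no continuous extension even to diffeomorphisms of class $C^1\cap H^s$.*

Section 7 shows that Weil–Petersson boundaries alone do not imply boundedness.

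Several ingredients come from earlier work. Factorizations like (1) are standard in sewing theory [Hu]. The winding function is due to Viklund and Wang [VW]. On $\Gamma$, the quantity $E/12$ is the two-loop Loewner potential of Luo and Maibach [LM], normalized to vanish on round annuli. The calculation in Section 4 is modelled on the first variation of the Liouville action in [TT]. For smooth diffeomorphisms, the Fock space cocycle was related to $I^L$ in [AST]. We do not use the formulas of [N2].

## 2. Quoted results

Primes denote $d/dz$, also on $S^1$. We write $\operatorname{Res}P$ for the coefficient of $z^{-1}$ in $P$, and $S\psi$ for the Schwarzian derivative. We identify a vector field $X(z)\partial_z$ with $X$, so that $\psi^*X=(X\circ\psi)/\psi'$. For $X=\sum X_nz^{n+1}$ put
$$T(X)=\sum X_nL_n,\qquad T_\psi(X)=T(\psi^*X)-\tfrac c{12}\operatorname{Res}(\psi^*X\cdot S\psi).$$
Let $H^\infty=\bigcap_k\operatorname{Dom}L_0^k$.

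**(R)** For a formal series $f$ and a Laurent polynomial $X$, we have $R(f)T_f(X)=T(X)R(f)$ on $V$ [FB, Ch. 8]. This is the integrated form of the Virasoro relations.

**(U)** For smooth $X$, the operator $T(X)$ acts on $H^\infty$ and depends continuously on $X$. The module integrates to a projective unitary representation $U$ of $\mathrm{Diff}(S^1)$ preserving $H^\infty$, and $U(\gamma)^{-1}T(X)U(\gamma)-T(\gamma^*X)$ is a scalar. Along a smooth path, phases can be chosen so that $\partial_tU(\gamma_t)\xi=U(\gamma_t)T(\dot\gamma_t/\gamma_t')\xi$ for $\xi\in H^\infty$ [GW, TL, FH].

**(S)** Suppose discs and annuli are glued into a sphere by real-analytic diffeomorphisms that depend real-analytically on a parameter. Then the normalized uniformizing maps extend conformally across the boundary circles and depend smoothly on the parameter [AB].

**(W1)** A welding pair $\gamma=(f,g)$ lies in $\mathrm{WP}$ if and only if $\|\log f'\|<\infty$ [TT]. Equivalently, $\gamma$ is absolutely continuous and $\log|\gamma'|\in H^{1/2}$ [Sh, Theorem 1.1]. Weil–Petersson curves are rectifiable.

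**(W2)** For $\gamma\in\mathrm{WP}$, we have $\varphi_\gamma\in W^{1,2}(\hat{\mathbb C})$ and $\mathcal D(\varphi_\gamma)=I^L(\gamma)-2\log|q|$ [VW, Theorems 1.2 and 1.4]. In our notation, $E(\gamma)=I^L(\gamma)$.

**(W3)** For $(f,g)\in\mathrm{WP}$, the Grunsky operator $K(f)$ satisfies $\det(1-KK^*)=e^{-I^L/12}$ [TT, Ch. 2]. A univalent function with $\|K(f)\|<1$ extends quasiconformally to the sphere [P, §9.4].

## 3. Compactness, Ward identities and the analytic cocycle

**Lemma 1.** *Each entry of $N(A)$ is a bounded continuous function of $A$. Every sequence of pairs has a subsequence along which either $A_n$ converges to a pair, or $N(A_n)$ converges entrywise to a form of rank one. The map $N$ is injective, and $N(A_n)\to N(A)$ entrywise if and only if $A_n\to A$.*

*Proof.* Normalize $g'(\infty)=1$ and write $f=qf^0$. Then $f^0$ and $g^\sharp$ lie in the compact class of normalized univalent functions, and
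$$\langle N(A)\xi,\eta\rangle=\langle q^\Lambda R(f^0)\xi,R(g^\sharp)\eta\rangle.$$
This is a polynomial in $q$, finitely many Taylor coefficients, and their conjugates. Pass to a subsequence along which $q$, $f^0$ and $g^\sharp$ converge. If $q\to0$, the limit form has rank one. Otherwise the limit maps form a pair, by Hurwitz's theorem.

Suppose $N(A_1)=N(A_2)$. With the formal series $j=f_2^0\circ(f_1^0)^{-1}$ and $k=g_1^\sharp\circ(g_2^\sharp)^{-1}$, this says
$$\langle q_1^\Lambda\xi,R(k)\eta\rangle=\langle q_2^\Lambda R(j)\xi,\eta\rangle .$$
Both $R(j)-1$ and $R(k)-1$ strictly lower the degree. Comparing degrees gives $R(j)=R(k)=1$ and $q_1^\Lambda=q_2^\Lambda$. Degrees 2 and 3 occur in $V$, so $q_1=q_2$.

If $j=z+bz^{n+1}+\cdots$ with $b\neq0$, the component of $R(j)$ of degree $-n$ is $bL_n\ne0$. Hence $j=z$, and likewise $k=z$. This proves injectivity. The last assertion follows from the subsequence alternative, since $N(A)$ never has rank one. ∎

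For $A\in\Gamma$, let $\phi$ map $\{e^{-\tau}<|z|<1\}$ conformally onto the region between $\Omega_\pm$, taking $S^1$ to $g(S^1)$. Define $\gamma_1,\gamma_2\in\mathrm{Diff}(S^1)$ and an operator $Q_A$ by
$$\phi=g\circ\gamma_1,\qquad f=\phi\circ(e^{-\tau}\gamma_2)\quad\text{on }S^1,\qquad Q_A=U(\gamma_1)e^{-\tau\Lambda}U(\gamma_2). \tag{5}$$
For a smooth welding pair $\gamma$ put $Q_\gamma=U(\gamma)$. In both cases $\|Q_A\|=1$, and $Q_A$ is the usual operator of $A$ up to a scalar.

**Lemma 2.** *Let $A=(f,g)$ be smooth. Suppose a bounded operator $Q$ preserves $H^\infty$, and $T_g(X)Q-QT_f(X)\in\mathbb CQ$ for all Laurent polynomials $X$. Then these differences vanish and $Q$ is a multiple of $N(A)$. In particular, $N(A)$ is a nonzero multiple of $Q_A$, and*
$$T_g(X)N(A)=N(A)T_f(X)\quad\text{on }H^\infty. \tag{6}$$

*Proof.* Assume $Q\ne0$. Put $X^\dagger(z)=z^2\overline{X(1/\bar z)}$. Reflection in the circle shows that $T_{g^\sharp}(X^\dagger)$ is the formal adjoint of $T_g(X)$. Hence by (R), the form
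$$b(\xi,\eta)=\langle QR(f)^{-1}\xi,R(g^\sharp)^{-1}\eta\rangle$$
satisfies $b(\xi,L_{-n}\eta)-b(L_n\xi,\eta)=k_nb(\xi,\eta)$. Here $k_n$ is the scalar in the hypothesis for $X=z^{n+1}$.

Thus $b$ spans a one-dimensional submodule for the natural action of the Virasoro algebra on forms. That algebra is perfect, so all $k_n$ vanish. An invariant form on $V$ is determined by its value at $(v,v)$. So $b$ is a multiple of the inner product, and $Q$ is a multiple of $N(A)$.

The operator $Q_A$ satisfies the hypothesis by (U), (5) and the relation $L_ne^{-\tau\Lambda}=e^{-n\tau}e^{-\tau\Lambda}L_n$. ∎

Put $P_\psi=h(\psi'/\psi)^2+\frac c{12}S\psi$.

**Lemma 3.** *For analytic pairs $A,B$ there is a scalar $\kappa$ with $N(A)N(B)=\kappa N(AB)$. For every vector field $Y$ holomorphic near $S^1$,*
$$\langle N(A)T(Y)N(B)v,v\rangle=\kappa\operatorname{Res}(YP_\psi). \tag{7}$$

*Proof.* By Runge's theorem, (6) holds for all $X$ holomorphic near $\hat{\mathbb C}\setminus(\Omega_+\cup\Omega_-)$. For a Laurent polynomial $X$, the chain rule for the Schwarzian gives
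$$T_{G\circ f_A}(X)=T_{f_A}(G^*X)-\frac c{24\pi i}\int_{f_A(S^1)}G^*X\cdot SG\,dw .$$
The same formula holds with $g_A$ in place of $f_A$, and the two integrals agree by Cauchy's theorem. The same argument applies to $F$ and $B$. Writing $AB=(f_C,g_C)$, we obtain
$$T_{g_C}(X)N(A)=N(A)T_\psi(X),\qquad T_\psi(X)N(B)=N(B)T_{f_C}(X).$$
Lemma 2 now gives $N(A)N(B)=\kappa N(AB)$. By (1) and (R),
$$\langle N(A)T_\psi(X)N(B)v,v\rangle=\kappa\langle T(X)v,v\rangle=\kappa h\operatorname{Res}\big(\psi^*X\,(\psi'/\psi)^2\big).$$
This is (7) for $Y=\psi^*X$. Runge's theorem gives it for all $Y$. ∎

**Lemma 4.** *Theorem 2(b) holds for analytic pairs.*

*Proof.* Let $\omega(u,w)=\operatorname{Res}(uw')$. This is an antisymmetric form that ignores constants. Put $\ell=\log(\psi/z)$ and $\ell_f=\log(f/z)$, and let $\ell_0$ be the mean of $\ell$ on $S^1$. Since $\ell-\ell_f=\log(G(w)/w)\circ f$, Cauchy's formula gives
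$$\omega(\ell,\ell_f)=\omega(\ell-\ell_f,\ell_f)=\log G'(\infty)+\log f'(0)-\ell_0 .$$
Similarly, $\omega(\ell,\log(g/z))=\log F'(0)+\log g'(\infty)-\ell_0$. Therefore
$$e^\lambda=\frac{F'(0)g'(\infty)}{G'(\infty)f'(0)}=\frac{q(AB)}{q(A)q(B)}. \tag{8}$$

Now replace $f$ by $f_t$, $0<t\le1$, and let a dot denote $t\,\partial_t$. All data are smooth in $t$ by (S). We have $\kappa=\langle N(A)t^\Lambda N(B)v,v\rangle$, so (7) with $Y=z$ gives
$$\dot\kappa=\kappa\big(\operatorname{Res}(zP_\psi)-h\big). \tag{9}$$

Differentiating the sewing equation gives $\dot\psi=\dot F\circ g=\dot G\circ f_t+z\psi'$. Multiply by $\psi'/\psi^2$ and take residues. With (8), this yields
$$\dot\lambda=\frac{\dot F'(0)}{F'(0)}-\frac{\dot G'(\infty)}{G'(\infty)}-1=\operatorname{Res}\big(z(\psi'/\psi)^2\big)-1 .$$

Next put $p=\log\psi'$, $m=\log f_t'$ and $n=\log g'$, so that $24\mu=\omega(p,m-n)$. Then $\dot m=1+zm'$, and
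$$p-n=(\log F')\circ g,\qquad \dot p=(\dot F'/F')\circ g,$$
$$p-m=(\log G')\circ f_t,\qquad \dot p-1-zp'=(\dot G'/G')\circ f_t.$$
By Cauchy's theorem, $\omega$ vanishes on the two functions in each line. Hence
$$\begin{aligned}24\dot\mu&=\omega(\dot p,m-p)+\omega(\dot p,p-n)+\omega(p,\dot m)\\&=\omega(zp',m-p)+\omega(p,zm')=-\operatorname{Res}(zp'^2)=2\operatorname{Res}(zS\psi).\end{aligned}$$
The last step uses $S\psi=p''-\frac12p'^2$ and $\operatorname{Res}(zp'')=0$.

Comparing with (9), we see that $\kappa e^{-h\lambda-c\mu}$ is constant in $t$. As $t\to0$ we have $\kappa\to1$. Replacing $f_t$ by $f_t/t$ changes neither $\lambda$ nor $\mu$, and this family extends analytically to $t=0$. There it is linear and $\psi=g$, so $\lambda=\mu=0$ by antisymmetry. The constant is therefore 1. ∎

## 4. Proof of Theorem 1

### Step 1. The energy of an analytic annulus

Let $A\in\Gamma$ be analytic, with data $(\gamma_1,\tau,\gamma_2)$ as in (5). Every triple with analytic $\gamma_i$ and $\tau>0$ arises in this way. Each $\gamma_i$ can be joined to the identity by linear interpolation of lifts to $\mathbb R$.

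Put $u_\phi=\log(z\phi'/\phi)$, which is single-valued on the annulus. At a point $w$ of either boundary curve, both $\operatorname{Im}u_\phi\circ\phi^{-1}$ and $\varphi_A$ measure the angle from $iw$ to the oriented tangent. So they agree modulo $2\pi$.

Choose the branch of $u_\phi$ so that they agree on the inner curve. The discrepancy on the outer curve lies in $2\pi\mathbb Z$, is continuous along the interpolation, and vanishes for a round annulus. It is therefore zero.

Thus $\operatorname{Im}u_\phi\circ\phi^{-1}$ extends $\varphi_A$ to a continuous, piecewise smooth function $\varphi$ that is harmonic between the curves. By the Dirichlet principle,
$$D(A)=\|u_f\|^2+\|u_\phi\|^2+\|u_g\|^2. \tag{10}$$

### Step 2. Variation of the inner parametrization

Keep $\gamma_1$ and $\tau$ fixed, and move $\gamma_2$ along the interpolating path. A dot now denotes the derivative along this path. For $z=e^{i\theta}$ write $X=\dot\gamma_2/\gamma_2'=iz\,x(\theta)$, where $x$ is real.

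By Lemma 2, $Q_A=sN(A)$, where $s=\langle Q_Av,v\rangle$ and $\|N(A)\|=1/|s|$. Apply (U), and (7) with $B$ the identity, for which $\psi=f$. We get $\dot s=s\operatorname{Res}(XP_f)$, and so
$$\partial_t\log\|N(A)\|=-\operatorname{Re}\operatorname{Res}(XP_f). \tag{11}$$

Define $y_\pm$ by
$$\dot f/f=y_+\circ f,\qquad \dot\phi/\phi=y_-\circ\phi,\qquad \dot g/g=y_-\circ g .$$
Since $\gamma_1$ is fixed, the two definitions of $y_-$ agree on $g(S^1)$. So $y_+$ is holomorphic inside $f(S^1)$, and $y_-$ is holomorphic outside it, including at $\infty$. Put $\chi_\pm(w)=wy_\pm'(w)$. Then
$$\dot u_f=\chi_+\circ f,\qquad \dot u_\phi=\chi_-\circ\phi,\qquad \dot u_g=\chi_-\circ g .$$
Write $u=u_f$. Differentiating $f=\phi\circ(e^{-\tau}\gamma_2)$, first in $t$ and then in $\theta$, gives
$$(y_+-y_-)\circ f=Xf'/f=ixe^u,\qquad (\chi_+-\chi_-)\circ f=x_\theta+xu_\theta .$$
The first identity and Cauchy's formula yield
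$$\dot a=\operatorname{Re}\big(y_-(\infty)-y_+(0)\big)=-\operatorname{Re}\operatorname{Res}\big(X(f'/f)^2\big). \tag{12}$$

Now differentiate (10). Conformal invariance of the Dirichlet integral, Green's formula and the Cauchy–Riemann equations give
$$\begin{aligned}\dot D&=\frac2\pi\int_{\Omega_+}\nabla\varphi\cdot\nabla\operatorname{Im}\chi_++\frac2\pi\int_{\hat{\mathbb C}\setminus\Omega_+}\nabla\varphi\cdot\nabla\operatorname{Im}\chi_-\\&=-\frac2\pi\int_{f(S^1)}\varphi\;d\operatorname{Re}(\chi_+-\chi_-)\\&=\frac2\pi\int_0^{2\pi}\operatorname{Im}u_\theta\,\big(x_\theta+x\operatorname{Re}u_\theta\big)\,d\theta\\&=-\frac2\pi\int_0^{2\pi}x\,\operatorname{Im}\big(u_{\theta\theta}-\tfrac12u_\theta^2\big)\,d\theta .\end{aligned}$$
The last bracket is the Schwarzian of $\theta\mapsto\log f(e^{i\theta})$. By the chain rule it equals $\frac12-z^2\big(Sf+\frac12(f'/f)^2\big)$. For any $P$ we have $\operatorname{Re}\operatorname{Res}(XP)=-\frac1{2\pi}\operatorname{Im}\int xz^2P\,d\theta$. Therefore
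$$\dot D=-4\operatorname{Re}\operatorname{Res}\Big(X\big(Sf+\tfrac12(f'/f)^2\big)\Big).$$
With (12), this gives
$$\dot E=-4\operatorname{Re}\operatorname{Res}(X\,Sf). \tag{13}$$

By (11)–(13), the quantity
$$\Delta(A)=\log\|N(A)\|-h\,a(A)-\tfrac c{48}E(A)$$
does not depend on $\gamma_2$. The reflection $A\mapsto A^\dagger$ preserves $\|N\|$, $a$ and $D$, and replaces the data by $(\gamma_2^{-1},\tau,\gamma_1^{-1})$. So $\Delta$ does not depend on $\gamma_1$ either. For the round annulus, $N=e^{-\tau\Lambda}$ and $a=D=0$. Hence $\Delta=0$ for every analytic $A\in\Gamma$.

### Step 3. Arbitrary pairs

Apply Step 2 to $A_r$ and let $r\uparrow1$. By definition, $a(A_r)\to a(A)$. By (2), $\|N(A_r)\|\le\|N(A)\|$ and the entries converge. So $\|N(A_r)\|\to\|N(A)\|$, whether or not the limit is finite.

The function $\varphi_{A_r}$ is the restriction of $\varphi_A$ to $f(r\mathbb D)\cup g(r^{-1}\mathbb D^*)$. Hence $D(A_r)$ increases to a limit $D_*\le D(A)$.

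If $D_*<\infty$, the minimizers for $A_r$ are bounded in $W^{1,2}(\hat{\mathbb C})$. This follows from the Poincaré inequality, since they agree on a fixed disc. A weak limit point equals $\varphi_A$ on $\Omega_+\cup\Omega_-$ and has energy at most $D_*$. Thus $D_*=D(A)$ in all cases, and Theorem 1 follows. ∎

## 5. The semigroup and its group of units

Let $f$ be bounded and univalent, with $f(0)=0$. For $r<1$, complete $f_r$ to an analytic welding pair $\alpha^r=(f_r,\tilde g^r)$ with $(\tilde g^r)'(\infty)>0$.

If the functional $\xi\mapsto\langle R(f)\xi,v\rangle$ is bounded, let $\xi_f\in H$ represent it. For $A=(f,g)\in\mathcal W$ we have $\xi_f=N(A)^*v$ and $\xi_{g^\sharp}=N(A)v$.

**Lemma 5.** *If $\xi_f$ exists, then $f(\mathbb D)$ is bounded by a Weil–Petersson curve.*

*Proof.* By Lemma 2, $N(\alpha^r)$ is a multiple of a unitary operator. So Theorem 1 and (W2) give
$$\exp\big(h\,a(\alpha^r)+\tfrac c{48}I^L(\alpha^r)\big)=\|N(\alpha^r)\|=\|N(\alpha^r)^*v\|=\|r^\Lambda\xi_f\|\le\|\xi_f\|. \tag{14}$$
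Since $h\,a(\alpha^r)\ge0$ and $c>0$, we get $I^L(\alpha^r)\le M$ with $M$ independent of $r$.

By (W3), $\|K(f_r)\|^2\le1-e^{-M/12}$. The Grunsky coefficients converge as $r\uparrow1$, so $\|K(f)\|<1$ and $f(\mathbb D)$ is a quasidisc.

Since $f$ is bounded, $a(\alpha^r)$ stays bounded as $r\uparrow1$. The inequality $\|\log f_r'\|^2\le M+4a(\alpha^r)$ then gives $\|\log f'\|<\infty$. Now apply (W1). ∎

### Proof of Theorem 2(a) and (c)

Lemma 5, applied to $f$ and $g^\sharp$, proves the first assertion of (a). So $AB$ is defined for $A,B\in\mathcal W$.

*Continuity of sewing.* Extend $f=f_A$ and $g=g_B$ to quasiconformal maps of the sphere fixing $0$ and $\infty$. This also extends $f_r$ and $g_r$, with the same dilatation bound.

For $r\le1$, let $\psi_r$ be the quasiconformal map fixing $0,1,\infty$ whose Beltrami coefficient is that of $g_r$ on $\mathbb D$ and that of $f_r$ on $\mathbb D^*$. Then $F_r=\psi_r\circ g_r^{-1}$ and $G_r=\psi_r\circ f_r^{-1}$ solve the sewing problem for $A_r,B_r$.

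The family $\psi_r$ is normal, and each limit point as $r\uparrow1$ solves the sewing problem for $A,B$. That solution is unique because quasicircles are conformally removable. Hence
$$\psi_r\to\psi\ \text{ uniformly},\qquad A_rB_r\to AB. \tag{15}$$
By (2), $N(A_r)N(B_r)\to N(A)N(B)$ strongly. Lemmas 1 and 3 now give the identity of forms
$$N(A)N(B)=\kappa(f,g)\,N(AB),\qquad \kappa(f,g)=\langle\xi_{g^\sharp},\xi_f\rangle. \tag{16}$$

*Nonvanishing of $\kappa$.* By (W2), $\mathrm{WP}\subset\mathcal W$. For $\gamma\in\mathrm{WP}$ we have $\gamma^\dagger=\gamma^{-1}$. So (16) shows that $N(\gamma)^*N(\gamma)$ and $N(\gamma)N(\gamma)^*$ are scalars, and $N(\gamma)$ is a nonzero multiple of a unitary.

For general $A,B\in\mathcal W$, complete $f$ and $g$ to welding pairs $\alpha=(f,\tilde g)$ and $\beta=(\tilde f,g)$. These lie in $\mathrm{WP}$ by Lemma 5. The scalar in (16) is the same for $(\alpha,\beta)$ as for $(A,B)$. Since $N(\alpha)N(\beta)\ne0$, we have $\kappa(f,g)\ne0$.

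Thus $N(AB)$ is bounded, and $AB\in\mathcal W$ by Theorem 1. Associativity follows from (16), the normalization in (2), and the injectivity of $N$.

*Units.* Suppose $AB$ is the identity pair $(z,z)$. The images of $F$ and $G$ are disjoint open sets containing $\mathbb D$ and $\mathbb D^*$, so they equal these discs. Hence $f_B(\mathbb D)$ is the whole interior of $g_B(S^1)$, and $B\in\mathrm{WP}$. This proves (a).

*Maximality.* Suppose $s_nN(A_n)\to Q$ weakly, where the $A_n$ are any elements of $\mathcal W$. Then $s_n\to s=\langle Qv,v\rangle$. By Lemma 1, either $Q$ has rank at most one, or $Q=sN(A)$ for some pair $A$ with $s\neq0$. In the second case $A\in\mathcal W$ by Theorem 1. Conversely, for $A\in\mathcal W$ the operators $N(A_r)$ converge strongly to $N(A)$. This proves (c). ∎

### Proof of Theorem 3

(a) We have shown that $\hat U:\mathrm{WP}\to PU(H)$ is an injective homomorphism. It extends $U$ by Lemma 2. The formula for $\langle\hat U(\gamma)v,v\rangle$ follows from Theorem 1 and (W2).

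*Continuity.* If $\gamma_n\to\gamma$ in $\mathrm{WP}$, the entries and the norms of $N(\gamma_n)$ converge. So the unitaries $\hat U(\gamma_n)$ converge weakly, hence strongly, to $\hat U(\gamma)$.

*Continuity of the inverse.* Suppose $e^{i\theta_n}\hat U(\gamma_n)\to\hat U(\gamma)$ strongly. The $(v,v)$ entry shows that $e^{i\theta_n}\to1$ and $\|N(\gamma_n)\|\to\|N(\gamma)\|$. By Lemma 1, $\gamma_n\to\gamma$ as pairs. Theorem 1 then gives $I^L(\gamma_n)\to I^L(\gamma)$.

Thus $(\log f_n',\log g_n')$ converges weakly in the direct sum of the two Dirichlet spaces, and its norm converges to the norm of the limit. It therefore converges strongly, which means that $\gamma_n\to\gamma$ in $\mathrm{WP}$.

*Density.* Let $\alpha=(f,\tilde g)\in\mathrm{WP}$, scaled so that $\tilde g'(\infty)>0$. By the Carathéodory kernel theorem, $\alpha^r\to\alpha$ as pairs. By (14), $\|N(\alpha^r)\|\to\|\xi_f\|=\|N(\alpha)\|$. So $\hat U(\alpha^r)\to\hat U(\alpha)$, and
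$$\alpha^r\to\alpha\quad\text{in }\mathrm{WP}. \tag{17}$$

*Closedness.* By the maximality argument, a unitary limit of operators $e^{i\theta_n}\hat U(\gamma_n)$ has the form $sN(A)$ with $A\in\mathcal W$. Then $N(A^\dagger)N(A)$ is a scalar. By (16) and Lemma 1, $A^\dagger A$ is the identity pair, so $A\in\mathrm{WP}$.

(b) Convergence of diffeomorphisms in $C^1$ implies convergence of their welding pairs, because the Beltrami coefficients of the radial extensions converge uniformly. So in the $C^1$ topology the entries of $N(\gamma)$ are continuous and $\|N(\gamma)\|$ is lower semicontinuous.

For $s>3/2$, we have $\mathrm{Diff}^s\subset\mathrm{WP}$ by (W1), and $H^s$ embeds continuously in $C^1$. Hence $\hat U:\mathrm{Diff}^s\to PU(H)$ is a Borel homomorphism of Polish groups. It is continuous by the Banach–Pettis theorem.

For sharpness, choose $\gamma$ with
$$\log|\gamma'(e^{i\theta})|=\text{const}+\sum_{k\ge1}2^{-k/2}\cos(2^k\theta).$$
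This function is $\frac12$-Hölder but is not in $H^{1/2}$. So $\gamma\in C^1\cap H^s$ for all $s<3/2$, while $N(\gamma)$ is unbounded by Lemma 5 and (W1). If smooth $\gamma_n$ tend to $\gamma$ in $C^1\cap H^s$, then $\|N(\gamma_n)\|\to\infty$. By Lemma 1, $\hat U(\gamma_n)\to0$ weakly, so there is no limit in $PU(H)$. ∎

## 6. The cocycle on $\mathcal W$

### Proof of Theorem 2(b)

Let $\lambda_r,\mu_r$ be the quantities (4) for $A_r,B_r$. By Lemma 4 and (15), it suffices to show that (4) is defined for $A,B$, and that $\lambda_r\to\lambda$ and $\mu_r\to\mu$. All logarithms below are taken modulo constants.

The curves are rectifiable, so $f_r'\to f'$ and $g_r'\to g'$ in $L^1(S^1)$. Together with (15), this gives $\lambda_r\to\lambda$.

For $\mu$, use the welding pairs $\alpha=(f,\tilde g)$ and $\beta=(\tilde f,g)$ of Section 5. Let $\alpha^r=(f_r,\tilde g^r)$ and $\beta^r=(\tilde f^r,g_r)$ be their analytic approximations. By (17), its reflected version, and Theorem 3(a),
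$$\alpha^r\to\alpha,\qquad \alpha^r\beta^r\to\alpha\beta\quad\text{in }\mathrm{WP}.$$

The exterior map of $\alpha\beta$ is $\hat g=G\circ\tilde g$. On $S^1$ we have $\psi=\hat g\circ\alpha$ and $f=\tilde g\circ\alpha$. The maps $\hat g$, $\tilde g$ and $\alpha^{\pm1}$ are absolutely continuous there, by (W1). So the chain rule gives
$$\log\psi'=\log f'+k\circ\alpha,\qquad k=\log\hat g'-\log\tilde g'\in H^{1/2}.$$
Composition with a quasisymmetric map is bounded on $H^{1/2}/\mathbb C$, with a bound depending only on the dilatation of a quasiconformal extension [NS]. Hence $\log\psi'\in H^{1/2}$, and $\mu$ is defined. The branch is unique up to a constant, since integer-valued $H^{1/2}$ functions are constant.

Likewise $\log\psi_r'=\log f_r'+k^r\circ\alpha^r$, and the convergence in $\mathrm{WP}$ gives $k^r\to k$ in $H^{1/2}/\mathbb C$.

The maps $(\tilde g^r)^{-1}\circ f_r$ are uniformly quasiconformal self-maps of $\mathbb D^*$ that fix $\infty$ and extend $\alpha^r$. They converge to $\tilde g^{-1}\circ f$, uniformly up to the boundary by Mori's theorem. So the operators of composition with $\alpha^r$ are uniformly bounded. On trigonometric polynomials the compositions converge uniformly, hence weakly in $H^{1/2}$. By density, $k^r\circ\alpha^r\to k\circ\alpha$ weakly.

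Thus $\log\psi_r'\to\log\psi'$ weakly in $H^{1/2}/\mathbb C$, while $\log(f_r'/g_r')\to\log(f'/g')$ strongly. The form $\omega(u,w)=\sum_n n\,u_{-n}w_n$ is bounded on this space, so $\mu_r\to\mu$. ∎

### Proof of Theorem 2(d)

On the Verma module define $N(A)=R(g^\sharp)^*R(f)$. Here the star reverses products, conjugates the coefficients coming from $g^\sharp$, fixes $\Lambda$, and replaces $L_n$ by $L_{-n}$. In the Poincaré–Birkhoff–Witt basis, each matrix entry is a polynomial in $(h,c)$, of degree bounded independently of $A$. For $h>0$ and $c>1$ the Verma module is unitary, and this is our previous operator.

Fix an entry of $r^\Lambda N(A)r^{2\Lambda}N(B)r^\Lambda$. It is a formal power series $Z(r;h,c)$ in $r$, with coefficients polynomial in $(h,c)$. For $h>0$ and $c>1$ it converges in $|r|<1$.

For these weights, $\kappa(r)=\langle N(A)r^{2\Lambda}N(B)v,v\rangle$ is holomorphic in $|r|<1$, with $\kappa(0)=1$. It has no zeros, by Section 5 applied to the pair $(f_A(r^2z),g_A)\in\mathcal W$. For real $r\in(0,1)$ it equals $e^{h\lambda_r+c\mu_r}$. Taking logarithms for two linearly independent weights shows that $\lambda_r$ and $\mu_r$ extend holomorphically to $|r|<1$.

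The chosen entry of $N(A_rB_r)$ equals $Z/\kappa$ for these weights. By polynomial interpolation, its coefficients as a polynomial in $(h,c)$ also extend holomorphically to $|r|<1$.

So the chosen entry of $e^{h\lambda_r+c\mu_r}N(A_rB_r)$ is holomorphic on $\mathbb D\times\mathbb C^2$. Its Taylor coefficients in $r$ agree with those of $Z$ for $h>0$, $c>1$, hence for all $(h,c)$. Thus $Z$ converges to it for all weights. Now let $r\uparrow1$ and use (15) and the limits $\lambda_r\to\lambda$, $\mu_r\to\mu$. ∎

**The reproducing kernel.** For bounded univalent $f$, Lemma 5 and Theorem 3 show that $\xi_f$ exists exactly when $f(\mathbb D)$ is bounded by a Weil–Petersson curve. This identifies the exact domain, among bounded univalent functions, of the reproducing kernel of [N2]. By (16), the kernel $\langle\xi_{f_2},\xi_{f_1}\rangle$ equals $e^{h\lambda+c\mu}$ evaluated at $(f,g)=(f_1,f_2^\sharp)$.

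## 7. Touching boundaries

Every pair bounded by two disjoint Weil–Petersson curves lies in $\mathcal W$. To see this, patch the two extensions supplied by (W2) with a smooth cutoff.

The smooth touching annuli of [HT] also lie in $\mathcal W$. Indeed, if $\pi(A)$ is the bounded operator constructed there, then $r^\Lambda\pi(A)r^\Lambda$ is a nonzero multiple of $N(A_r)$. So $\pi(A)$ is a nonzero multiple of $N(A)$.

For touching Weil–Petersson curves, the manner of contact matters.

**Proposition 6.** *Let $b>1/2$. Let $\delta$ be a function on $\mathbb R/2\pi\mathbb Z$ that is smooth and positive away from $0$, and equals $|\theta|\,(\log(1/|\theta|))^{-b}$ near $0$. Let $g(z)=z$, and let $f$ map onto $\{\rho e^{i\theta}:\rho<e^{-\delta(\theta)}\}$. Then both boundaries are $C^1$ Weil–Petersson curves, and $N(f,g)$ is bounded if and only if $b>1$.*

*Proof.* The domain $\Omega_+$ is starlike with $C^1$ boundary. By Lindelöf's theorem, $\varphi_A$ is the harmonic extension to $\Omega_+$ of the boundary function $\arctan\delta'(\theta)$. On $\Omega_-$ it vanishes.

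Near $0$ we have $\delta'(\theta)=\operatorname{sgn}(\theta)\,k(|\theta|)$, where $k(\rho)\sim(\log(1/\rho))^{-b}$ and $k'(\rho)=O(k(\rho)/\rho)$. This is the trace of the function $k(\rho)\cos\sigma$, written in polar coordinates $(\rho,\sigma)$ on a half-disc. That function has finite energy because $2b>1$. Hence $\arctan\delta'\in H^{1/2}$.

Since $\Omega_+$ is a radial bi-Lipschitz image of $\mathbb D$, it follows that $\|u_f\|<\infty$. Also $\|\log(f/z)\|<\infty$, because $f$ is bounded and univalent. So $\|\log f'\|<\infty$, and the inner curve is Weil–Petersson.

An admissible $\Phi$ is absolutely continuous on almost every ray. Use the coordinates $e^{-t+i\theta}$ and apply the Cauchy–Schwarz inequality across the gap $0<t<\delta(\theta)$. This gives
$$\pi D(A)\ge\int\frac{(\arctan\delta')^2}{\delta}\,d\theta,$$
which diverges for $b\le1$.

For $b>1$, take $\Phi=(t/\delta)\arctan\delta'$ in the gap. This extends $\varphi_A$ continuously, and its energy in the gap is at most $C\int(\delta'^2/\delta+\delta\,\delta''^2)\,d\theta<\infty$. Theorem 1 completes the proof. ∎
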